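\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate,hyperref}

\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fk}{\mathfrak{k}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Irreducibility of Polarized Automorphic Galois Representations at Every Prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
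We prove that every member of the compatible system attached to a regular algebraic polarized cuspidal automorphic representation of $\GL_n$ over a totally real or CM field is irreducible. There is no condition on $n$, on the weight or on the prime. In particular, Dai's density-one theorem for systems of type $G_2$ holds at every coefficient place. The proof places the representation in a Taylor--Wiles family and polarizes this family by means of a Shimura variety. Level raising and level lowering then show that the adjoint Selmer group of its central fiber vanishes.
\end{abstract}

\maketitle

\section{Introduction}

Under Langlands reciprocity, cuspidality is expected to correspond to irreducibility. Let $K$ be totally real or CM. A regular algebraic polarized cuspidal automorphic representation $\pi$ of $\GL_n(\mathbb{A}_K)$ gives rise to a compatible system
$$\{\rho_\lambda:\Gal_K\to\GL_n(\overline{E}_{\pi,\lambda})\}_\lambda$$
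of semisimple representations, indexed by the finite places of a number field $E_\pi$ \cite[Theorem 2.1.1]{BLGGT14}. The irreducibility conjecture says that none of them is reducible.

For $n\le3$ the conjecture goes back to Ribet \cite{Ri77}, Taylor \cite{Ta95}, and Blasius and Rogawski \cite{BR92}. In higher dimension, the general results leave out some coefficient places. Calegari and Gee \cite{CG13} (for $n\le5$ and $K$ totally real) and Xia \cite{Xi19} (for $n\le6$) obtained a set of primes of density one. Hui \cite{Hu23} showed that for $n\le6$ there are only finitely many exceptions. For arbitrary $n$, Barnet-Lamb, Gee, Geraghty and Taylor \cite{BLGGT14} obtained density one in extremely regular weight, and Patrikis and Taylor \cite{PT15} obtained positive density in every weight. Feng and Whitmore \cite{FW25} reached density one when $7\nmid n$ and either $4\nmid n$ or $n/4$ is prime. Dai \cite{Dai26} then treated seven-dimensional systems of type $G_2$, again with density one, and used this to remove the condition $7\nmid n$. For non-polarized representations in dimensions three and four, see \cite{BH25,Sh26}.

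The arguments in the polarized case for $n\ge4$ either apply potential automorphy theorems to the constituents of $\rho_\lambda$ or compare Frobenius elements statistically. Neither method reaches a prescribed prime. The first also needs the constituents to be polarized, which fails for the subgroup $\mathrm{SL}_3$ of $G_2$. Using a different method, we prove the conjecture in full.

\begin{thm}\label{main}
Let $K$ be totally real or imaginary CM, let $n\ge1$, and let $\{\rho_\lambda\}_\lambda$ be the compatible system attached to a regular algebraic polarized cuspidal automorphic representation $\pi$ of $\GL_n(\mathbb{A}_K)$. Then $\rho_\lambda$ is irreducible for every $\lambda$.
\end{thm}

The proof has three steps. First, multiplicity one places $\rho=\rho_\lambda$ in a family of pseudorepresentations over a polydisc of Taylor--Wiles variables. Since $\pi$ is cuspidal, the whole exterior square of this family occurs in the cohomology of a Shimura variety. Poincar\'e duality then shows that the family comes from a representation with a perfect polarization. Let $V$ be its central fiber, so that $V^{\mathrm{ss}}=\rho$. Second, we show that the adjoint Selmer group of $V\oplus\eta$ vanishes, for characters $\eta$ whose Hodge--Tate weights fill the gaps between those of $\rho$. Otherwise the Selmer group would be nonzero along a hypersurface, where the monodromy is large enough to derive a contradiction. Third, an Euler characteristic count shows that all constituents of $\rho$ are polarized. If there were more than one, we could twist a single constituent and remain automorphic, which is impossible.

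We patch without residual hypotheses as Newton and Thorne do \cite{NT23}, following Pan \cite{Pa22}. We use Scholze's ultrafilters \cite{Sc18} and Sweeting's ultraprimes \cite{Sw20}. Reducible points are analyzed with the generalized matrix algebras of Bella\"iche and Chenevier \cite{BC09}, and with Fitting ideals in the manner of Mazur and Wiles. Lemma \ref{good} computes a tame version of the height pairing in \cite{Ne06}. Level raising through the Petersson pairing goes back to \cite{Ta89,BG06}. Our level lowering is a form of Mazur's principle, suggested by Taylor's use of places with $q\equiv1$ in \cite{Ta08}. The automorphic input is Theorem \ref{kottwitz}, which we assemble from the endoscopic classification and the work of Kisin, Shin and Zhu. Some of its sources are still preprints.

In the setting of \cite[Theorem 1.1]{Dai26} we can determine the monodromy at every place.

\begin{cor}\label{g2}
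Suppose that $n=7$ and that the derived monodromy group of one $\rho_{\lambda_0}$ is $G_2$. Then the derived monodromy group of every $\rho_\lambda$ is $G_2$.
\end{cor}

The hypothesis in Thorne's theorem \cite{Th22} on adjoint Selmer groups also becomes a condition on $\pi$ alone.

\begin{cor}\label{adjoint}
Let $\lambda\mid p$. Suppose that $\pi$ is not isomorphic to its twist by any nontrivial finite order character of $\Gal(K(\zeta_{p^\infty})/K)$. Then the adjoint Bloch--Kato Selmer group of the polarized representation $\rho_\lambda$ vanishes.
\end{cor}

Section 2 contains a reduction step and sets up the patching. Section 3 constructs the polarized family, and Section 4 proves the vanishing of the Selmer group. Theorem \ref{main} is proved in Section 5 and the corollaries in Section 6.

\section{Preliminaries}

\subsection{Polarizations and a reduction}

Let $p$ be the residue characteristic of $\lambda$. Coefficients lie in a finite extension $E/\mathbb{Q}_p$ with ring of integers $\cO$. We enlarge $E$ freely, and ``irreducible'' means absolutely irreducible. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $-1$.

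Let $K$ be imaginary CM, with maximal totally real subfield $F$ of degree $d$, and fix a complex conjugation $c$. For a representation $U$ of $\Gal_K$ put $U^\dagger=(U^c)^\vee$. A \emph{polarization} of $U$ is a perfect pairing with $\langle gx,g^cy\rangle=\langle x,y\rangle$. If it is symmetric or alternating, then $\End U$ extends to a representation $\ad U$ of $\Gal_F$, on which $c$ acts by minus the adjoint.

\begin{lem}\label{split}
Let $V$ be polarized, with pairwise nonisomorphic constituents. Every irreducible subrepresentation $U\simeq U^\dagger$ of $V$ has a polarized complement. In particular, $V$ is semisimple if all its constituents satisfy $U\simeq U^\dagger$.
\end{lem}
\begin{proof}
The composite $U\to V\simeq V^\dagger\to U^\dagger$ is nonzero, since $U$ occurs only once.
\end{proof}

For a de Rham representation $W$ of $\Gal_F$ put $W^*=W^\vee(1)$ and
$$\chi(W)=\sum_{\sigma:F\to\overline E}\#\{h\in\mathrm{HT}_\sigma(W):h<0\}-\sum_{u\mid\infty}\dim W^{c_u}.$$
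We apply this and all cohomological notation to representations of $\Gal_K$ by inducing them to $\Gal_F$. If such a $W$ has no Hodge--Tate weight zero, then
\begin{equation}\label{sign}
\chi(W)=-\frac12\sum_{\sigma:K\to\overline E}\ \sum_{h\in\mathrm{HT}_\sigma(W)}\sgn h.
\end{equation}
If $U$ has regular weights, then $\chi(\ad U)$ is $0$ for a symmetric polarization and $-d\dim U$ for an alternating one.

Let $S$ be a finite set of places containing the $p$-adic places and those where $W$ ramifies. We call $W$ \emph{generic} if $H^2(F_u,W)=0$ for $u\in S$ and $H^1_g(F_u,W)=H^1_f(F_u,W)$ for $u\mid p$. In that case $\dim H^1_f(F,W)\ge\chi(W)$ by Poitou--Tate duality. The Weil--Deligne representations of $\rho_\lambda$ are pure at all finite places \cite{Ca12,Ca14}. Hence successive extensions of constituents of weight zero tensor products of such representations are generic.

\begin{prop}\label{reduction}
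It suffices to prove that $\rho=\rho_\lambda$ is irreducible under the following hypotheses.
\begin{enumerate}[(i)]
\item $K$ is imaginary CM, $n\ge3$, and $\rho^\dagger\simeq\rho$.
\item Some $\rho_{\lambda_0}$ is Lie-irreducible, and the image of $\rho$ in $\mathrm{PGL}_n$ has connected Zariski closure.
\item There is a nonempty finite list of de Rham characters $\eta_j=\eta_j^\dagger$ and an integer $n_0$ such that, at every embedding, $\tilde\rho=\rho\oplus\bigoplus_j\eta_j$ has Hodge--Tate weights $-n_0,\dots,n_0$, each occurring once. There is also a de Rham character $\mu$ with $\mu\mu^c=\varepsilon^{-1}$.
\item $K/F$ is unramified at all finite places, and $d>2n^2$. The set $S$ of places of $F$ above $p$ or below a ramified place of $\pi,\eta_j,\mu$ consists of places split in $K$. All these data arise by base change from an extension $K_0/F_0$ with the same properties, and $[F:F_0]$ is even.
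\end{enumerate}
\end{prop}
\begin{proof}
We use Xia's reduction \cite{Xi19}; see \cite[Propositions 4.13 and 4.14]{Hu23} and \cite[\S1.2]{FW25}. It replaces $\pi$ by a polarized cuspidal representation over an imaginary CM field, whose irreducibility at $\lambda$ implies that of $\rho_\lambda$. After this replacement some $\rho_{\lambda_0}$ is Lie-irreducible, and $K$ is the maximal CM subfield of the connectedness field. The latter implies that the component group of the monodromy is generated by products $cc'$ of two complex conjugations.

If $n=2$, a reducible $\rho$ would be a sum of algebraic Hecke characters, contradicting cuspidality. So we may take $n\ge3$. By \cite[Lemma A.2.5]{BLGGT14} we can twist so that $\rho^\dagger\simeq\rho$, and we can find the characters in (iii).

Thorne \cite{Th22} proved that $H^1_f(F,\ad\rho_{\lambda_0})=0$ whenever $\rho_{\lambda_0}$ stays irreducible over the cyclotomic tower, as it does here. Every summand of $\ad\rho_{\lambda_0}$ thus has $\chi\le0$. Since the total is zero, every summand has $\chi=0$. Apply this to the derived monodromy Lie algebra $\mathfrak g$. At each embedding, its number of negative weights is its number of positive roots. The fixed space of an involution of $\mathfrak g$ has at least this dimension, with equality only for Chevalley involutions. So every complex conjugation is a Chevalley involution, and $cc'$ acts on $\mathfrak g$ by an inner automorphism. By Schur's lemma, the projective monodromy group of $\rho_{\lambda_0}$ is connected. This passes to $\lambda$ by Serre's theorem on component groups, applied to $\{\End\rho_\lambda\}_\lambda$.

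Finally, a solvable CM base change gives (iv). It preserves cuspidality by (ii).
\end{proof}

We assume (i)--(iv) until the end of Section 5.

\subsection{Unitary groups}

A \emph{weight} $\mathbf h$ of rank $m$ is a family of $m$-element sets $h_\sigma\subset\mathbb{Z}$ with $h_{\sigma c}=-h_\sigma$. A \emph{parameter} of weight $\mathbf h$ is a formal sum $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_k$ of regular algebraic polarized cuspidal representations with $\rho_{\Pi_i}^\dagger\simeq\rho_{\Pi_i}$, such that $\rho_\Pi=\bigoplus\rho_{\Pi_i}$ has Hodge--Tate weights $\mathbf h$. Its \emph{shape} is the resulting partition of $\mathbf h$. The group $\{\pm1\}^k$ acts on $\rho_\Pi$ by scalars on the summands.

Let $G_m$ be the unitary group of the form $\sum x_i\bar x_i$. Let $\mathcal A_{\mathbf h}$ be its space of algebraic automorphic forms of weight $\mathbf h$, of hyperspecial level at the inert places. For $m\ge3$, choose a diagonal hermitian form that has signature $(2,m-2)$ at one real place and is isomorphic to $\sum x_i\bar x_i$ at all other places. Its unitary group has a compact Shimura variety over $K$ of dimension $2(m-2)$. Let $\mathcal H^i_{\mathbf h}$ be the corresponding \'etale cohomology.

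Every eigensystem in $\mathcal A_{\mathbf h}$ has a de Rham Galois representation that satisfies local-global compatibility at the split places, up to semisimplification \cite{La11,Ca12,Ca14}. We normalize by powers of $\mu$ and $\varepsilon$ so that these representations, and the middle cohomology, are conjugate self-dual. These fixed twists are suppressed. For an unramified split place $u$ put $t_u=\prod_{i\ne j}(\alpha_i-q_u\alpha_j)$, where the $\alpha_i$ are the Frobenius eigenvalues. This Hecke operator kills every eigensystem whose Arthur parameter is not generic. It is nonzero on every parameter in the above sense.

\begin{thm}\label{kottwitz}
For a suitable choice of the hyperspecial subgroups, there are characters $\varsigma_\Pi$ of $\{\pm1\}^k/\langle-1\rangle$, depending only on the shape of $\Pi$, with the following properties. In the Grothendieck groups of representations of $\prod'_{u\ \mathrm{split}}\GL_m(F_u)$, and of its product with $\Gal_K$, we have
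$$[\mathcal A_{\mathbf h}]=\sum_{\varsigma_\Pi=1}[\Pi],\qquad\sum_i(-1)^i[\mathcal H^i_{\mathbf h}]=\sum_\Pi[\Pi]\otimes[(\wedge^2\rho_\Pi)^{\varsigma_\Pi}]$$
modulo non-generic Arthur parameters. The $\Pi$ occur only in the middle degree. If the shape of $\Pi$ descends to $K_0$, then $\varsigma_\Pi=1$.
\end{thm}
\begin{proof}
The first formula and the assertion on degrees follow from the multiplicity formula for generic parameters of pure inner forms \cite{Mo15}, \cite[Theorem 1.7.1]{KMSW14}. This is unconditional by \cite{AGIKMS,HD26}. Choose the Whittaker datum and the pure inner twist over $F_0$, the latter trivial at the finite places as in \cite[\S1]{NT21}. At each inert place choose a hyperspecial subgroup whose tempered spherical representations are generic for this datum. Then $\varsigma_\Pi$ is a product of characters indexed by the real places, each depending only on how the weights of the $\Pi_i$ interleave there. If the shape descends to $K_0$, every factor occurs an even number of times.

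The second formula is the one that Kottwitz \cite[\S\S9--10]{Ko90} derives from the multiplicity formula and from a stable expression for the Frobenius--Hecke traces. Such an expression, in terms of elliptic stable distributions, is \cite[Theorem 1]{KSZ}. The test functions are stable cuspidal at $d\ge2$ real places. So the simple trace formula applies, and these distributions equal the discrete parts of the stable trace formulas; see \cite[\S4]{La11}.
\end{proof}

\subsection{Ultraprimes and Selmer groups}

Fix a nonprincipal ultrafilter on the positive integers. Limits and products over $N$ are taken along it. An \emph{ultraprime} $v=(v_N)$ is a sequence of degree one places of $K$ whose residue characteristics tend to infinity. Put $q_v=\lim q_{v_N}\in\mathbb{Z}_p^\times$.

Let $L$ be the extension of $K(\zeta_{2p})$ cut out by the semisimplified reduction of $\tilde\rho$. Let $Q$ be a finite set of ultraprimes lying over distinct rational primes. Let $\Gamma_N$ be the Galois group over $F$ of the maximal pro-$p$ extension of $L$ unramified outside $S\cup Q_N$. These groups have a bounded number of generators. Let $\Gamma$ be the inverse limit of the ultraproducts of the $\Gamma_N/O_N$, over sequences of open normal subgroups $O_N$ of bounded index. It is a topologically finitely generated profinite group, and its representations are the limits of representations of the $\Gamma_N$. Let $\Gamma_K$ be its subgroup fixing $K$.

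Each $v\in Q$ gives an arithmetic Frobenius $\Phi_v$ and an inertia generator $\tau_v$, with $\Phi_v\tau_v\Phi_v^{-1}=\tau_v^{q_v}$. We normalize $\tau_v$ by a fixed basis of $\mathbb{Z}_p(1)$. By Chebotarev's theorem, \emph{every element of $\Gamma_K$ is the Frobenius of a further ultraprime}.

We define the cohomology of $\Gamma$ by limits of continuous cochains. In degree one this is continuous cohomology. With finite coefficients, the groups $H^i(\Gamma_N\cap\Gal_K,-)$ have bounded order and agree with the usual cohomology with restricted ramification \cite[\S10.4]{NSW}. Hence Poitou--Tate duality and the Euler characteristic formula pass to the limit.

For $W$ de Rham at $p$, let $\Sel^Q(W)$ be the group of classes that lie in $H^1_g$ at $p$. Let $\Sel(W)$ be the subgroup of those unramified at $Q$. The dual Selmer groups, defined by the orthogonal local conditions, are denoted by $\Sel_Q(W^*)\subseteq\Sel(W^*)$. If $W$ is generic at $S$ and $W^\Gamma=0$, then
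\begin{equation}\label{GW}
\begin{aligned}
\dim\Sel(W)-\dim\Sel(W^*)&=\chi(W),\\
\dim\Sel^Q(W)-\dim\Sel_Q(W^*)&=\chi(W)+\textstyle\sum_{v\in Q}\dim H^2(K_v,W).
\end{aligned}
\end{equation}
We will often use Sah's lemma in the following form. If a normal subgroup $\mathcal N$ acts trivially on $W$, and a central element of $\Gamma_K/\mathcal N$ acts by a scalar other than $1$, then $H^1(\Gamma_K,W)$ injects into $\Hom(\mathcal N,W)$.

We call $v$ a \emph{Taylor--Wiles prime} if $q_v=1$ and $\tilde\rho(\Phi_v)$ has distinct eigenvalues. For such $v$ there is a homomorphism $\kappa_v:\Gamma_K\to p^{-c_0}\mathbb{Z}_p$, unramified outside $v$ and $v^c$, with $\kappa_v^c=-\kappa_v$ and $\kappa_v(\tau_v)=1$. Here $c_0$ depends only on $K$. Indeed, let $h_K$ be the class number and $w_K$ the number of roots of unity of $K$. If $\mathfrak a^{h_K}=(x)$, send $\mathfrak a$ to $(x/\bar x)^{w_K}$ modulo $v_N$. Then take $p$-parts, pass to the limit and rescale.

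\begin{lem}\label{primes}
\begin{enumerate}[(i)]
\item Let $r$ be a semisimple representation of $\Gamma_K$ such that $\det U\cdot\det U^c$ has finite order for each constituent $U$. Then $\varepsilon(\ker r)$ is open.
\item There is $g\in\ker\varepsilon$ such that $\log\tilde\rho(g)$ has distinct eigenvalues.
\item There are a set $Q_0$ of Taylor--Wiles primes and two units of $F$, with Kummer cocycles $k_1,k_2$, such that the matrix $(k_i(\Phi_v))_{i,\,v\in Q_0}$ has rank two.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The image of $r$ has reductive Lie algebra. So every homomorphism from it to $\mathbb{Q}_p$ is a linear function of the $\log\det U$. These are anti-invariant under $c$, while $\log\varepsilon$ is invariant.

(ii) By Sen's theorem, the Lie algebra of the image of $\tilde\rho$ contains elements with distinct eigenvalues. By purity, (i) applies to $\tilde\rho$, so $\tilde\rho(\ker\varepsilon)$ is open in this image.

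(iii) Take two independent units. By (i) and Sah's lemma, $k_1$ and $k_2$ are independent on $\mathcal N=\ker(\tilde\rho,\varepsilon)$. Now choose Frobenius elements in $g\mathcal N$.
\end{proof}

From now on, $Q$ denotes a finite set of Taylor--Wiles primes containing $Q_0$.

\begin{lem}\label{complex}
Let $B$ be a complete Noetherian local domain, flat over $\cO$, with finite residue field. Let $W$ be a representation of $\Gamma$ on a finite free $B$-module. Suppose that the finite-dimensional quotients of $W[1/p]$ become semistable over a fixed extension and have bounded weights. Then the locus in $\operatorname{Spec}B[1/p]$ where $W$ is generic is open.

Let $z$ be a point of this locus. Suppose that near $z$, at each $v\in Q$, the representation $W$ is the sum of a trivial one and one on which $\Phi_v-1$ is invertible. Then near $z$ there is a complex $P^0\to P^1\to P^2$ of finite free modules with $\rk P^1-\rk P^0-\rk P^2=\chi(W_z)$, such that
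$$H^0(P\otimes B')=(W\otimes B')^\Gamma,\qquad H^1(P\otimes B')=\Sel(W\otimes B')$$
for $B$-algebras $B'$ that are finite over $E$. Apart from the rank formula, the same holds for $\Sel^Q$.
\end{lem}
\begin{proof}
The cochains of $\Gamma_K$ in $W$ form a complex of completed free $B$-modules. Its reduction has finite cohomology, in degrees $0$ to $2$. So it is perfect, and after inverting $p$ the same holds for $\Gamma$.

Where $H^2(F_u,W)=0$, the cocycles $Z^1(F_u,W)$ form a vector bundle. For $u\mid p$, the semistable locus is a closed subscheme \cite[Theorem 2.5.5]{Ki08}. Applied to the universal extension of $1$ by $W$, this shows that the de Rham cocycles are represented by a coherent quotient of the dual bundle. Its fiber dimension is at least that of $Z^1_f$, which is constant, with equality exactly where $H^1_g=H^1_f$. So genericity is open, and on the generic locus $H^1/H^1_g$ is a vector bundle $\mathcal Q_u$.

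The mapping fiber of the map from the global complex to $\bigoplus\mathcal Q_u[-1]$ computes $\Sel^Q$. For $\Sel$, add to the target the quotients of the local complexes at $Q$ by their unramified parts. These are perfect, of Euler characteristic zero. There is no $H^3$, because $H^0(W_z^*)=0$.
\end{proof}

\subsection{Determinants}

Let $\Pi$ be one of $\pi$, $\eta_j$, $\pi\boxplus\eta_j$, and let $m$ be its rank. For $v\in Q$, order the eigenvalues of $\rho_\Pi(\Phi_v)$, starting with those of $\rho$.

Let $B$ be a complete Noetherian local $\cO$-algebra with finite residue field. A \emph{deformation} over $B$ is a continuous determinant $D=D^\dagger$ of $\Gamma_K$ in the sense of \cite{Ch14} that lifts the residual determinant of $\rho_\Pi$. It is equipped, at each $v\in Q$, with a decomposition into characters $\Phi_v\mapsto U_{v,i}$, $\tau_v\mapsto\delta_{v,i}$ lifting the chosen ordering. We call $(\delta_{v,i})$ its \emph{nebentypus}. At $u\mid p$ we require the following: modulo each open ideal, the span of the translates of $\tr D$ is a subquotient of a lattice in a representation that is semistable over $K_u'$, with weights in $[-n_0,n_0]$. Here $K'_u/K_u$ is a fixed extension, large enough for all automorphic forms used below. This condition is preserved by enlarging the ideal and by finite intersections. So there is a universal deformation ring $R$, an algebra over $\Lambda=\cO[[\delta_{v,i}-1]]$.

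The algebra $\mathcal E=R[\Gamma_K]/\ker(\tr D)$ is a finite $R$-module \cite[Proposition 3.6]{WE18}. It is the span of the translates of $\tr D$. A lattice whose finite quotients are all torsion semistable, with bounded weights, is semistable \cite{Li07}. Hence \emph{all $\mathcal E[1/p]$-modules of finite dimension over $E$ are de Rham}.

Let $z$ be a point of $R[1/p]$ at which every $\Phi_v$ has distinct eigenvalues. Let $\rho_1,\dots,\rho_k$ be its constituents, and put $W_{ij}=\Hom(\rho_j,\rho_i)$. Over a complete local $E$-algebra $B'$ deforming $z$, every quotient of $\mathcal E\otimes B'$ through which the trace factors is a generalized matrix algebra \cite[\S1.4]{BC09}. We write $\mathcal B_{ij}$ for its modules of entries. Unless stated otherwise, we use the quotient on which the trace form is nondegenerate. The deformation is \emph{split} if $\mathcal B_{ij}=0$ for all $i\ne j$.

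\begin{lem}\label{rigid}
Suppose that $\rho_i^\dagger\simeq\rho_i$ and $\Sel(\ad\rho_i)=0$ for all $i$.
\begin{enumerate}[(i)]
\item A split deformation of $z$ is determined by its nebentypus.
\item Suppose that $\Sel(W_{ij})=0$ for all $i\ne j$ with $\{i,j\}\ne\{1,2\}$. Then in each of the above quotients, $\mathcal B_{ij}=0$ for these pairs, and $\mathcal B_{12}$ and $\mathcal B_{21}$ are each generated by $\dim\Sel(W_{12})$ elements.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Two such deformations that agree modulo an ideal of length one differ by a class in $\bigoplus\Sel(\ad\rho_i)$.

(ii) For $i\ne j$, the local cohomology of $W_{ij}$ at $Q$ vanishes. So extensions of $\rho_j$ by $\rho_i$ as $\mathcal E$-modules lie in $\Sel(W_{ij})$. Each $\rho_i$ with $i\ge3$ therefore forms a block by itself. The dual of the fiber of $\mathcal B_{12}$ embeds in the space of extensions \cite[Theorem 1.5.5]{BC09}. The same holds for $\mathcal B_{21}$, and $W_{21}\simeq W_{12}^c$.
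\end{proof}

\begin{lem}\label{fitting}
Let $X_N\to B_N$ be augmented commutative $B_N$-algebras whose augmentation ideals $\fp_N$ have a bounded number of generators. Let $y_N\in\fp_N$, and let $z_N:B_N\to\cO/p^{j_N}$ be $\cO$-algebra maps with $j_N\to\infty$. Suppose that $0$ is the only limit of $B_N$-linear derivations of $X_N$ at $z_N$ that kill $y_N$. Then there are $f_N\in X_N$ with $f_N\fp_N\subseteq(y_N)$ and $\lim z_N(f_N)\ne0$.
\end{lem}
\begin{proof}
The modules $\fp_N/(\fp_N^2,y_N)\otimes\cO/p^{j_N}$ have bounded length. Otherwise they would have cyclic quotients of length tending to infinity, giving a nonzero derivation in the limit. Since Fitting ideals commute with base change, we can take $f_N$ in the Fitting ideal of $\fp_N/(y_N)$.
\end{proof}

\subsection{Patched automorphic forms}

Let $\Delta_{v,N}$ be the $p$-part of the multiplicative group of the residue field at $v_N$, modulo its $p^{c_1}$-torsion. We choose $c_1$ so that $p^{c_1}$ kills all $p$-power torsion in $\GL_{n+1}(K)$. Let $M_N$ be the module of $\cO$-valued forms on $G_m$ with the weight of $\Pi$ and the following level. At $S$ we take the newform level of $\Pi$, and at $v_N$ the kernel of the map from the Iwahori subgroup to $\Delta_{v,N}^m$. The finite stabilizers die in $\Delta_N=\prod_v\Delta_{v,N}^m$, so $M_N$ is free over the quotient $\cO[\Delta_N]$ of $\Lambda$.

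Except in the proof of Proposition \ref{trace}, we localize $M_N$ at the residual determinant of $\rho_\Pi$. Let $\TT_N$ be the $\Lambda$-algebra generated by the unramified Hecke operators at split places and the Bernstein operators $U_{v,i}$. It carries a determinant with the properties listed above, and it has a bounded number of generators; see \cite{NT23}.

Let $\TT$ be the ultraproduct of the $\TT_N$. A homomorphism from $\TT$ to a finite ring is an ultraproduct of homomorphisms. So a homomorphism $\TT\to B$ with the chosen residual ordering gives a deformation. For a $\Lambda$-algebra $B$ as above put
$$M(B)=\varprojlim_j\ \prod_NM_N\otimes_\Lambda B/\mathfrak m_B^j\qquad\text{(ultraproducts)}.$$
This is the completion of a free $B$-module, in general of infinite rank, and $\TT$ acts on it. Convergence of operators on $M(B)[1/p]$ refers to the $p$-adic operator norm.

Given $j$, suppose that $q_{v_N}\equiv1$ modulo a high enough power of $p$. Then the quadratic relations of the Hecke algebra at $v$ \cite{Vi16} become $T_s^2=1$ modulo $(p,\delta_{v,1}-1,\dots,\delta_{v,m}-1)^j$. Modulo this ideal, \emph{the symmetric group $S_m$ therefore acts, permuting the $U_{v,i}$ and the $\delta_{v,i}$}. At Iwahori level, $\sum_{w\in S_m}w$ is the trace to spherical level. Write $\prod_{i<j}(x_i-y_j)=\sum a_\nu(x)b_\nu(y)$. This polynomial vanishes at $y=wx$ for $w\ne1$, so
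\begin{equation}\label{vandermonde}
\prod_{i<j}(U_{v,i}-U_{v,j})=\sum_\nu a_\nu(U_v)\Big(\sum_{w\in S_m}w\Big)b_\nu(U_v).
\end{equation}

Put $s_{v,i}=\log\delta_{v,i}$ and $A=\cO[[s_{v,i}/p^r]]$. We call the generic fiber of $A$ the \emph{disc}, and we shrink it by increasing $r$ whenever convenient. Put $\widehat A=E[[s_{v,i}]]$.

\begin{lem}\label{family}
There are a $\TT$-stable decomposition $M(A)[1/p]=\mathcal L\oplus M'$ and an element $e\in\TT[1/p]$ with the following properties. The module $\mathcal L$ is free of rank one, and its eigensystem $\theta_\Pi:\TT\to A$ specializes to $\Pi$ at the origin. Moreover $\theta_\Pi(e)\in1+pA$, and $e^k\to0$ on $M'$.
\end{lem}
\begin{proof}
Choose a fixed unramified Hecke operator $e_0$ that projects the forms of spherical level at $Q$ onto the $\Pi$-eigenspace. This eigenspace is a line, by Theorem \ref{kottwitz}. Consider the fiber at the origin. By \eqref{vandermonde}, the product of $e_0$ with the Vandermonde factors maps it into the module generated by this line under the $U_{v,i}$. Since the eigenvalues of each $\Phi_v$ are distinct, that module is a sum of eigenlines, permuted simply transitively by $S_m^Q$. Multiplying by a polynomial in the $U_{v,i}$, we obtain an element $e$ acting on the fiber as a projector of rank one.

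For large $r$, the action of $e$ on $M(A)$ is congruent to this constant projector modulo a high power of $p$. Newton's iteration then converges to an idempotent conjugate to it. The eigenvalues on its image are power-bounded, so they lie in $A$.
\end{proof}

Let $D_\Pi$ be the determinant of $\theta_\Pi$. When $Q$ is enlarged, oldforms show that the new family restricts to the old one on the locus where the new variables vanish.

The involution $g\mapsto\bar g$ of $G_m$ takes the coefficient system to its dual, and it takes our level subgroup to a conjugate. Composing it with the Petersson pairing gives a pairing on $M_N$ that is perfect up to a bounded power of $p$. At $v\in Q$, taking adjoints reverses the order of the $U_{v,i}$ and the $\delta_{v,i}$ in the limit. We correct this by the longest element of $S_m$. The result is a $B$-bilinear pairing on $M(B)[1/p]$, nondegenerate on every fiber, for which $\TT$ is self-adjoint.

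On the Shimura variety, $g\mapsto\bar g$ induces a $c$-semilinear automorphism of the tower \cite[Theorem 2.1]{BG16}. Together with Poincar\'e duality, the same construction gives a pairing on cohomology that also satisfies $\langle gx,g^cy\rangle=\langle x,y\rangle$.

\section{Polarized Families}

Let $\eta$ be one of the $\eta_j$, and let $\eta_A$ be the character $D_\eta$.

\subsection{General points}

Let $Y$ be the germ at the origin of the disc or of an irreducible hypersurface in it. A property holds at a \emph{general} point of $Y$ if it holds near the origin outside a countable union of proper analytic subsets. Such points accumulate at the origin, by Baire's theorem.

\begin{lem}\label{general}
Consider the family $D_\pi$ or $D_\pi\oplus\eta_A$. At a general point $z$ of $Y$, the following hold.
\begin{enumerate}[(i)]
\item Every constituent satisfies $\rho_i^\dagger\simeq\rho_i$.
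\item For some $v\in Q$, the eigenvalues of $\tau_v$ are multiplicatively independent.
\item The image of $\Gamma_K$ is Zariski dense in $\prod_i\GL(\rho_i)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $U\not\simeq U^\dagger$ be a constituent at a point $z$. Let $I_v$ and $I'_v$ be the disjoint sets of indices of the eigenvalues of $\Phi_v$ on $U$ and on $U^\dagger$. The character $\det U$ is de Rham. Evaluate it on the units of Lemma \ref{primes}(iii) and use the reciprocity law. We find that, for $i=1,2$,
$$\sum_{v\in Q}k_i(\Phi_v)\Big(\sum_{a\in I_v}s_{v,a}-\sum_{a\in I'_v}s_{v,a}\Big)$$
equals a constant determined by the Hodge--Tate weights of $\det U$. So $z$ lies in one of countably many affine subspaces of codimension two.

(ii) The germ $Y$ lies in at most one hyperplane, and $|Q|\ge2$.

(iii) By (ii), the identity component of the monodromy group is a Levi subgroup. It suffices to show that $\Gamma_K$ does not permute its blocks. If it did, the trace of some $\rho_i$ of dimension greater than one would vanish on a coset of an open subgroup. This trace is $g\mapsto\tr D_\pi(\mathbf 1_Ig)$, where $\mathbf 1_I$ is a spectral projector of some $\Phi_v$, defined over the whole disc. Since $z$ is general, the function would vanish on that coset along $Y$, and hence at the origin. By Proposition \ref{reduction}(ii), the coset is dense in the projective monodromy group of $\rho$. So $\tr\mathbf 1_I=0$, which is absurd.
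\end{proof}

\subsection{The cohomology of the Shimura variety}

Let $\mathbf T$ be the ultraproduct of the abstract Hecke algebras that define the $\TT_N$. Let $\mathbf G$ be the ultrapower of $\Gal_K$.

\begin{prop}\label{trace}
\begin{enumerate}[(i)]
\item There is a polarized representation $H$ of $\mathbf G$ on a finite free $\widehat A$-module, with $\tr(g\mid H)=\tr\wedge^2D_\pi(g)$.
\item $D_{\pi\boxplus\eta}=D_\pi\oplus\eta_A$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Pi$ be $\pi$ or $\pi\boxplus\eta$. Let $C_N$ be the perfect complex over $\cO[\Delta_N]$ computing the cohomology of the Shimura variety with the weight and level of $M_N$. If the level is not neat, we pass to a fixed neat normal subgroup and insert the averaging idempotent. This introduces only bounded denominators.

\emph{A trace identity.} Use Theorem \ref{kottwitz} and induction on the rank. They show that the sum of the cuspidal parameters of a given weight is an integral combination of representations induced from products $\mathcal A_{\mathbf h_1}\otimes\dots\otimes\mathcal A_{\mathbf h_k}$, modulo non-generic terms. Substitute this into the non-cuspidal terms of both formulas of the theorem. For $x\in\mathbf T$ divisible by a fixed $t_u$, and $g\in\mathbf G$, we obtain
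\begin{equation}\label{identity}
\tr(xg\mid C_N)=\tr\big(x\cdot\tr\wedge^2D(g)\mid M_N\big)+\sum_\alpha\tr\big(x\,f_\alpha\,y_\alpha(g)\mid M_{\alpha,N}\big).
\end{equation}
The index set is finite and independent of $N$. Each $M_{\alpha,N}$ is a module like $M_N$ for a product of at least two definite unitary groups, with a fixed level at $S$. It is made a $\mathbf T$-module by a shuffle of the indices at each $v\in Q$, as in the formula for the Jacquet module of an induced representation. The operator $f_\alpha$ is a fixed Hecke operator at $S$, namely a constant term. The operator $y_\alpha(g)$ is a fixed polynomial in the traces of $g$ and $g^2$ on the factors. The identity holds at every character of $\Delta_N$, hence in $E[\Delta_N]$. Its terms have bounded denominators.

Choose $e_0$ in Lemma \ref{family} divisible by $t_u$. Choose it also to project onto the $\Pi$-eigenspace in all these finitely many spaces at spherical level, including the cohomology.

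\emph{Construction of $H$.} Let $B=\widehat A/(s)^k$, and let $B^\circ$ be the image of $A$ in $B$. Let $j_N\to\infty$ slowly, and put $\mathbb E=(\prod_N\cO/p^{j_N})[1/p]$. Regard $C=(C_N\otimes^{\mathbf L}B^\circ/p^{j_N})_N$ as an object of the ultraproduct of the derived categories, with $p$ inverted. The amplitude is bounded, so an endomorphism of $C$ that vanishes on cohomology is nilpotent.

For $k=1$, the proof of Lemma \ref{family} shows that $e$ acts on the cohomology as an idempotent. Its image is the $\Pi$-part of the spherical cohomology, tensored with $\mathbb E$, and it lies in the middle degree. For general $k$, the $(s)$-adic filtration shows that $e^2-e$ is nilpotent. It also shows that the resulting idempotent $\tilde e$, a polynomial in $e$, cuts out a finite free $B\otimes\mathbb E$-module in the middle degree. The pairing on this module is perfect, as we see modulo $(s)$. A basis and its dual basis therefore split a shift of this module off $\tilde eC$. The complementary idempotent vanishes on cohomology, so it is zero. Hence traces on $\tilde eC$ are traces on this module.

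Specialize along $\lim:\mathbb E\to E$ and let $k\to\infty$. We obtain a finite free polarized $\widehat A$-module $H$ with commuting actions of $\mathbf T$ and $\mathbf G$. The same construction applies to the other terms of \eqref{identity}, and it gives zero for those in which $\Pi$ does not occur.

\emph{Conclusion.} Replace $x$ by $\tilde ex$ in \eqref{identity} and pass to the limit. If $\Pi=\pi$, then $\Pi$ occurs on no proper product, by strong multiplicity one. This proves (i).

If $\Pi=\pi\boxplus\eta$, the only proper product that contributes is $G_n\times G_1$. The fiber of its localized module is irreducible under the Hecke algebra at $S$. By Burnside's theorem and Nakayama's lemma, $\mathbf T$ acts on that module through a character $\theta'$. Looking at newforms, we see that $\theta'$ is the eigensystem of $D_\pi\oplus\eta_A$. Since $\varsigma_\Pi=1$, the rank of $H$ is $\binom n2$. Taking $g=1$, and computing the coefficient of $\theta'$ from $x=1$, we get
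$$\tr(x\mid H)+n\,\theta'(x)=\binom{n+1}2\theta_\Pi(x)\qquad(x\in\mathbf T).$$
The first term is a sum of characters of $\mathbf T$. Linear independence of characters now gives $\theta'=\theta_\Pi$.
\end{proof}

\begin{prop}\label{lattice}
After shrinking the disc, $D_\pi$ is the determinant of a generically semisimple representation $\rho_A:\Gamma_K\to\GL_n(A)$ that is polarized over $A[1/p]$. Its fiber $V$ at the origin does not depend on $Q$.
\end{prop}
\begin{proof}
Let $\mathcal R$ be the ring of convergent power series in the $s_{v,i}$. It is an excellent regular local ring with completion $\widehat A$. Since $\Phi_v$ has distinct eigenvalues in $\mathcal R$, the determinant $D_\pi$ comes from a sum $\mathcal V=\bigoplus\mathcal V_i$ of irreducible representations over the fraction field. By Lemma \ref{general}, we may fix a polarization of each $\mathcal V_i$.

Let $(\varpi)$ be a prime of height one. Apply Lemma \ref{general} to the hypersurface it defines, and let $(e_a)$ be an eigenbasis for the element $\tau_v$ given by part (ii). The stable $\mathcal R_{(\varpi)}$-lattices are the $\bigoplus\varpi^{x_a}\mathcal R_{(\varpi)}e_a$, where $x$ satisfies a system of inequalities $x_a-x_b\le m_{ab}$. The difference of two solutions is constant on each residual constituent. These constituents are distinct and fixed by $\dagger$, so passing to the dual lattice acts by $x\mapsto\beta-x$ for some integral vector $\beta$. By convexity, $\beta/2$ satisfies the inequalities. It defines a self-dual stable lattice after adjoining $\sqrt\varpi$. In $\mathcal V_i$, a stable lattice is homothetic to its dual if and only if $x-\beta/2$ is constant.

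By Lemma \ref{general}, the representations $\wedge^2\mathcal V_i$ (when nonzero) and $\mathcal V_i\otimes\mathcal V_j$ are irreducible. The same discussion applies to them, with basis $e_a\wedge e_b$. By Lemma \ref{split}, $H$ is generically their direct sum. After localizing at a prime of $\widehat A$ above $\varpi$, the projectors are polynomials in $\tau_v$. So each of these representations has a self-dual lattice over an extension of $\mathcal R_{(\varpi)}$ of ramification index one. Hence the parity of $\beta_a+\beta_b$ is constant on each of them. Since $n\ge3$, the parity of $\beta_a$ is constant on each $\mathcal V_i$.

As $\mathcal R$ is factorial, we can rescale the pairing on each $\mathcal V_i$ so that $\beta$ is even at every prime of height one. The intersection of the self-dual lattices is then a reflexive stable module. It is the sum of the rank one eigenspaces of $\Phi_v$, so it is free. Its pairing is perfect in codimension one, so it is perfect. This gives $\rho_A$.

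The description of self-dual lattices shows that $\rho_A$ is unique over $\mathcal R$ up to isomorphism. The family for a larger set $Q$ restricts to a polarized family, which is generically semisimple by Lemma \ref{split}. So $V$ is independent of $Q$.
\end{proof}

We have $V^{\mathrm{ss}}=\rho$. Moreover $V$ is unramified at $Q$, because $\tau_v$ is unipotent on $V$ and commutes with $\Phi_v$. From now on we work on the disc for $\Pi=\pi\boxplus\eta$, with the family $\varrho=\rho_A\oplus\eta_A$. By Lemma \ref{complex}, we may assume that $\End\varrho$ is generic on the whole disc.

\subsection{Auxiliary primes}

Let $Y$ be as in \S3.1. By Lemmas \ref{split} and \ref{general}, $\varrho_z=\bigoplus\rho_i$ is semisimple at a general point. The projectors onto the $\rho_i$ are spectral projectors of $\Phi_v$. So this decomposition extends over all of $Y$.

Let $\fk$ be the $E$-span of the $\kappa_v$ for $v\in Q$. For $i\ne j$ we have $\chi(W_{ij})=0$, by \eqref{sign}. By Lemma \ref{complex}, $\Sel(W_{ij}\otimes\exp\kappa)$ is the kernel of a square matrix depending on $z\in Y$ and on small $\kappa\in\fk$. Its derivative at $\kappa=0$ gives a linear map
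$$\partial_{ij}:\fk\to\Hom(\ker,\operatorname{coker}).$$
A class $\phi$ is killed by $\partial_{ij}(\kappa)$ if and only if it \emph{lifts along $\kappa$}, that is, lifts to $\Sel(W_{ij}\otimes(1+t\kappa))$ with $t^2=0$. We call $z$ \emph{good for $Q$} if all the groups $\Sel_Q((\ad\rho_i)^*)$ vanish and all the maps $\partial_{ij}$ are surjective. By \eqref{GW} and Lemma \ref{complex}, this is a Zariski open condition on the part of $Y$ where the $\rho_i$ are irreducible and the $\Phi_v$ have distinct eigenvalues.

\begin{lem}\label{good}
After enlarging $Q$, the general points of $Y$ are good.
\end{lem}
\begin{proof}
By openness, it suffices to make one general point $z$ good. Let $\mathcal N$ be the kernel of $(\varrho_z,\tilde\rho,\varepsilon)$ on $\Gamma_K$. By Lemmas \ref{primes}(ii) and \ref{general}(ii), there is $g_1\in\ker\varepsilon$ with $g_1^{p^k}\to1$ whose logarithm has distinct eigenvalues in $\tilde\rho$ and in $\varrho_z$. We will only add ultraprimes whose Frobenius lies in one of the cosets $g_1^{p^k}\mathcal N$.

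Let $0\ne\psi\in\Sel_Q((\ad\rho_i)^*)$. By Lemma \ref{primes}(i) and Sah's lemma, $\psi(\mathcal N)$ spans a nonzero $\GL(\rho_i)$-stable subspace of $\End\rho_i$. Such a subspace is not contained in the image of $g_1-1$. So $\psi$ is locally nontrivial at some ultraprime with Frobenius in $g_1\mathcal N$. Finitely many such primes give the first condition.

Now let $W=W_{ij}$, and take cocycles $\phi\in\Sel(W)$ and $\psi\in\Sel(W^*)$. Their cup product in $H^2(\Gamma_K,E(1))$ is locally trivial. It is therefore trivial, since the class number kills the obstruction. Write $\phi\cup\psi=d\beta$. Let $\kappa=\sum a_v\kappa_v$ involve only new primes, and suppose that $\phi+t\phi_1$ is a lift along $\kappa$. Then $d\phi_1=-\kappa\cup\phi$, so
$$\phi_1\cup\psi-\kappa\cup\beta$$
is a $2$-cocycle. Its local invariants sum to zero.

At an old place $u$, the invariant is linear in the local restriction of $(\kappa,\phi_1)$. It vanishes when $\kappa$ is locally zero, by orthogonality. So it is a fixed multiple of $\kappa(\mathrm{Frob}_u)$. At a new place $v$ with Frobenius $g$, we have $\phi=dx$ locally, where $x=(g-1)^{-1}\phi(g)$. Then $\phi_1-\kappa x$ is a local coboundary, and the invariant is $\pm a_v(\langle x,\psi(g)\rangle-\beta(g))$. The same computation applies at $v^c$. Thus $\sum a_vH_v(\phi,\psi)=0$, where
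$$H_v(\phi,\psi)=\langle(g-1)^{-1}\phi(g),\psi(g)\rangle\pm\langle(g^c-1)^{-1}\phi(g^c),\psi(g^c)\rangle+O(1).$$
The error term depends only on $v,\phi,\psi,\beta$, and it is bounded independently of $v$.

Let $(\phi_a)$ and $(\psi_b)$ be bases. They have the same size $r$, by \eqref{GW}. We claim that the matrices $(H_v(\phi_a,\psi_b))$ span $M_r(E)$. Suppose that $\sum c_{ab}H_v(\phi_a,\psi_b)=0$ for all $v$. Take $g=g_1^{p^k}\nu$ with $\nu\in\mathcal N$, multiply by $p^k$, and let $k\to\infty$. We get
$$\sum c_{ab}\Big(\langle(\log g_1)^{-1}\phi_a(\nu),\psi_b(\nu)\rangle\pm\langle(\log g_1^c)^{-1}\phi_a(\nu^c),\psi_b(\nu^c)\rangle\Big)=0.$$
The closed normal subgroup generated by inertia at $Q$ is killed by $\tilde\rho$ and $\varepsilon$, and it is Zariski dense in $\prod\GL(\rho_i)$. Its image therefore contains a central element acting on $W$ by a scalar other than $1$. So Sah's lemma applies to $W$, $W^*$ and their conjugates. These four representations are irreducible and pairwise nonisomorphic. Hence the tuples $(\phi_a(\nu),\psi_b(\nu),\phi_a(\nu^c),\psi_b(\nu^c))$ are Zariski dense in the space of all tuples. This forces $c_{ab}=0$ and proves the claim.

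Add finitely many primes whose matrices span. Then the kernel of $\partial_{ij}$ has codimension at least $r^2$, so $\partial_{ij}$ is surjective.
\end{proof}

\begin{cor}\label{diagonal}
At a good general point of the disc or of a hypersurface, each $\rho_i$ has a symmetric polarization and $\Sel(\ad\rho_i)=0$. In particular, the polarization of $\rho_A$ is symmetric.
\end{cor}
\begin{proof}
Differentiating $\varrho$ at $z$ gives classes in $\Sel^Q(\ad\rho_i)$ with arbitrary diagonal values on the $\tau_v$. So $\Sel(\ad\rho_i)$ has codimension $|Q|\dim\rho_i$ in $\Sel^Q(\ad\rho_i)$. By \eqref{GW}, its dimension is $\chi(\ad\rho_i)$. This number is zero for a symmetric polarization and negative for an alternating one. For the last assertion, take $Y$ to be the disc and use Lemma \ref{good}.
\end{proof}

\section{Vanishing of the Selmer Group}

\begin{thm}\label{selmer}
For each $\eta=\eta_j$ we have $\Sel(\ad(V\oplus\eta))=0$.
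\end{thm}

Throughout this section we assume that the theorem fails for $\eta$. We put $\Pi=\pi\boxplus\eta$, $m=n+1$ and $\theta=\theta_\Pi$. By Proposition \ref{trace}(ii), $\theta$ is the eigensystem of $\varrho$.

\subsection{A point with a one-dimensional Selmer group}

\begin{prop}\label{point}
There are a set $Q$ containing two primes $v_0,v_1$, a point $z$ of the disc, and an element $\kappa\in\fk$ unramified at $v_0,v_1$, with the following properties.
\begin{enumerate}[(i)]
\item $\varrho_z=\bigoplus_{i=1}^k\rho_i$, where $\rho_i\simeq\rho_i^\dagger$ is irreducible and $\Sel(\ad\rho_i)=0$. For $i\ne j$ with $\{i,j\}\ne\{1,2\}$ we have $\Sel(W_{ij})=0$.
\item $W=W_{12}$ is irreducible, $\Sel(W)$ is a line $E\phi$, and $\phi$ does not lift along $\kappa$.
\item The only coincidence among the eigenvalues of $\varrho_z(\tau_{v_0})$ is between one eigenvalue on $\rho_1$ and one on $\rho_2$.
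\item $\tau_{v_1}$ acts on $\rho_1$ by a scalar of infinite order in $\mathbb{Z}_p^\times$, and trivially on the other $\rho_i$.
\item For small $(a,b)$, the representation $\rho_1\exp(a\kappa+b\kappa_{v_0})\oplus\rho_2\oplus\dots\oplus\rho_k$ has the same determinant as the fiber of $\varrho$ with the same nebentypus.
\end{enumerate}
\end{prop}
\begin{proof}
We first show that $\ad(V\oplus\eta)^\Gamma=0$. A nonzero invariant $X$ commutes with each $\Phi_v$. Applying $\tr(X\,\cdot\,)$ to derivatives of $\varrho$ gives de Rham homomorphisms $f:\Gamma\to E$ with arbitrary values on the $\tau_v$. This contradicts the reciprocity law $\sum_vk_1(\Phi_v)f(\tau_v)=0$.

Since $\chi(\ad\varrho)=0$, Lemma \ref{complex} now shows that the locus $Z_Q$ where $\Sel(\ad\varrho)\ne0$ is defined by a single equation near the origin. It contains the origin, so it contains an irreducible hypersurface germ $Y$. Choose $(Q,Y)$ so that the number $k$ of constituents at a general point is minimal. For $Q'\supseteq Q$, some hypersurface $Y'\subseteq Z_{Q'}$ contains $Y$. By minimality, the decomposition into $k$ summands extends to $Y'$. By Lemma \ref{good} and openness, we may thus assume that the general points of $Y$ are good.

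Let $z$ be a general point of $Y$. We may assume that $Y$ is smooth at $z$ and that $r_{ij}=\dim\Sel(W_{ij})$ is constant on $Y$ near $z$. By Corollary \ref{diagonal}, some $r_{ij}$ is nonzero. Twisting the summands identifies $\fk^k$ with a subspace of the tangent space of the disc. If $(\kappa_i)$ is tangent to $Y$, the corresponding first order deformation is split. By Lemma \ref{rigid}(i) it is the twist by $(\kappa_i)$. Since the $r_{ij}$ are constant, all Selmer classes lift to it. So the maps
$$(\kappa_i)\mapsto\partial_{ij}(\kappa_i-\kappa_j)$$
all vanish on a subspace of codimension at most one. They have rank $r_{ij}^2$, and nonzero maps belonging to different pairs have different kernels. Hence exactly one pair, say $\{1,2\}$, has $r_{ij}\ne0$, and $r_{12}=1$. This gives (i) and (ii), for a suitable $\kappa$.

Add any two Taylor--Wiles primes $v_0,v_1$, let $Y'\supseteq Y$ be as above, and choose $z$ inside the new disc. The line through $z$ that twists $\rho_1$ by multiples of $\kappa$ is not contained in $Y'$. Indeed, the family along it would otherwise be split, hence equal to the twist, whose Selmer group is generically zero. By Weierstrass preparation, $Y'$ has points arbitrarily near $z$ with any prescribed sufficiently small coordinates at $v_0$ and $v_1$. Replace $z$ by such a point satisfying (iii) and (iv). Properties (i) and (ii) persist, by semicontinuity and because $Y'\subseteq Z_Q$.

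For (v), restrict $\varrho$ to a formal line $(a,b)=(t,\beta t)$. For all but at most one $\beta$, the class $\phi$ does not lift along $\kappa+\beta\kappa_{v_0}$. Fix such a $\beta$. By Lemma \ref{rigid}(ii), the only off-diagonal blocks are those in positions $(1,2)$ and $(2,1)$. Both vanish at $t=0$. Suppose that the $(1,2)$ block is nonzero, of order $l$ in $t$. Conjugate so as to divide it by $t^l$. The $(2,1)$ block then vanishes modulo $t^2$. By Lemma \ref{rigid}(i), the diagonal blocks modulo $t^2$ are the twists. So we have lifted $\phi$, a contradiction. Hence the determinant is split on all these lines, and it equals that of the twist. This proves (v).
\end{proof}

\subsection{Level raising}

Let $\phi'$ span $\Sel(W_{21})$ and let $\psi$ span $\Sel(W^*)$. Let $\mathcal N$ be the kernel of $(\varrho_z,\varepsilon,\kappa,\kappa_{v_0})$. By Sah's lemma applied to $\tau_{v_1}$, the images of $\mathcal N$ under $\phi,\phi',\psi$ span $W,W_{21},W^*$. In each of these spaces the coinvariants of $\tau_{v_0}$ form a line. Choose $g_\infty\in\tau_{v_0}\mathcal N$ such that
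\begin{equation}\label{nonzero}
\phi(g_\infty),\ \phi'(g_\infty),\ \psi(g_\infty)\ \text{ are nonzero in these coinvariants.}
\end{equation}
By Lemma \ref{primes}(i) and Proposition \ref{point}(iv), there is an element $\zeta$, killed by $\kappa$ and $\kappa_{v_0}$, that acts on $\rho_1$ by the scalar $\varepsilon(\zeta)$ and trivially on the other $\rho_i$. We may assume that $\varepsilon(\zeta)$ has infinite order and that $\zeta^{p^\nu}\to1$. Put $g_\nu=g_\infty\zeta^{p^\nu}$. For $\nu\le\infty$ define
$$\fd_\nu=\prod_{i\ne j}\big(\alpha_i-\varepsilon(g_\nu)\alpha_j\big)\in R,$$
where the $\alpha_i$ are the eigenvalues of $g_\nu$. We number them so that $\alpha_1$ and $\alpha_2$ are the two that coincide at $z$ when $\nu=\infty$.

Let $P$ be a small polydisc with the coordinates $(a,b)$ of Proposition \ref{point}(v), and put $\widehat P=E[[a,b]]$. Let $R_P$ be the base change of $R$ to $P$. In $\widehat P$, the element $\theta(\fd_\infty)$ is a unit times $b^2$. For large finite $\nu$, the element $\theta(\fd_\nu)$ is a unit times $b$.

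For large $\nu$, let $v$ be an ultraprime with Frobenius $g_\nu$. Then $q=q_v$ is not a root of unity, the $\alpha_i(z)$ are distinct, and $\alpha_1/\alpha_2$ is the only ratio equal to $q$. Define $M^v$ and $\TT^v$ by adding Iwahori level at $v$, without adjoining the operators $U_{v,i}$. The affine Hecke algebra $\mathcal H_q$ acts on $M^v$, and $\fd_\nu$ lifts to its central element $\fd\in\TT^v$. In what follows, tangent vectors have constant nebentypus.

\begin{lem}\label{tangent}
No nonzero tangent vector of $R$ at $z$ kills $\fd_\infty$. For large $\nu$, Lemma \ref{rigid} also holds for $\TT^v$ at $z$, and no nonzero tangent vector of $\TT^v$ at $z$ kills $\fd$.
\end{lem}
\begin{proof}
By Lemma \ref{rigid}, a nonzero tangent vector $R\to E[t]/(t^2)$ is not split. Its off-diagonal entries are $\phi$ and $\phi'$, and their product is a nonzero multiple of $t$. Consider the $2\times2$ block in which $g_\infty$ has its repeated eigenvalue. Its discriminant is a nonzero multiple of $t\,\phi(g_\infty)\phi'(g_\infty)$, which is nonzero by \eqref{nonzero}. This proves the first assertion. By continuity it holds for $\fd_\nu$ too, when $\nu$ is large.

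An extension between the $\rho_i$ can ramify at $v$ only if it is a class in $H^1(W)$, and such a class cannot ramify at $v^c$. Pair it with $\psi$, which is nontrivial at $v$ by \eqref{nonzero}. The reciprocity law shows that the class is unramified at $v$. By conjugation, no extension ramifies at $v^c$ either. So the proof of Lemma \ref{rigid} applies to $\TT^v$.

In a deformation of $z$, the element $\log\tau_v$ lies in the $q$-eigenspace of $\Phi_v$. It is therefore a single entry in $\mathcal B_{12}$, and this entry vanishes at $z$. For a tangent vector we have $t\mathcal B_{12}=0$, because the trace form is nondegenerate. So every tangent vector of $\TT^v$ is unramified at $v$ and comes from $R$.
\end{proof}

Put $w=\fd_\infty-\theta(\fd_\infty)\in R_P$. By Lemma \ref{tangent}, it generates the kernel of $\theta$ in the completed local ring at $z$. At the points $(a,0)$ with $a\ne0$ small, all the Selmer groups in Lemma \ref{rigid} vanish, so $w$ vanishes in the local ring. Hence there is $\Theta\in R_P$ with $\Theta w=0$ such that $\theta(\Theta)(a,0)$ is not identically zero.

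Choose $\gamma\in\cO[\Gamma_K]$ acting on $\varrho_z$ as a nonzero multiple of the projector onto $\rho_1$. For large $\nu\le\infty$ put
$$\mathsf P(X)=\prod_{i\ge3}(X-\alpha_i)^{m+m!},\qquad\xi_\nu=\tr D\big(\gamma\,\mathsf P(g_\nu)(2g_\nu-\alpha_1-\alpha_2)\big).$$
These are analytic functions near $z$, and $\theta(\xi_\infty)$ is a unit times $b$. Modulo $\fd_\infty$, the completed local ring of $R_P$ at $z$ is a quotient of $E[[a,b]]$. In it, $w$ is a unit times $b^2$, and $w\xi_\infty$ is a unit times $b^3$. Therefore
\begin{equation}\label{isolated}
(\fd_\infty,\ w\xi_\infty,\ \Theta)\ \text{ contains a power of the maximal ideal at }z.
\end{equation}

Let $y_1,y_2,\dots$ generate the ideal of $z$ in $R_P$. Let $\Omega$ be the ball $|y_i|<|p|^r$ in the generic fiber of $R_P$, and put $R^\circ=R_P[[y_i/p^r]]$. We fix $r$, \emph{independently of $\nu$}, so large that the following hold. The inclusion \eqref{isolated} is valid in $R^\circ[1/p]$. The functions $e$, $t_u$, and $\alpha_i-\alpha_j$ for $\{i,j\}\ne\{1,2\}$, have constant nonzero absolute value on $\Omega$ for large $\nu$. Finally, $\fd_\nu\to\fd_\infty$ and $\xi_\nu\to\xi_\infty$ uniformly on $\Omega$.

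We say that a point $z'\in\Omega(\cO')$ \emph{occurs at level $v$} if it is the eigensystem of a nonzero functional $M^v(\cO')\to\cO'$. Here $\cO'$ is the ring of integers of a finite extension of $E$, made a $\Lambda$-algebra by $z'$. Note that the points of $\Omega$ are unramified at $v$.

\begin{prop}\label{raise}
For every large $\nu$ there is a point $z_\nu\in\Omega$ that occurs at level $v$ and satisfies $\fd_\nu(z_\nu)=\Theta(z_\nu)=0$ and $\max_i|y_i(z_\nu)|\ge|p|^{r+1}$.
\end{prop}
\begin{proof}
\emph{Step 1: localization at $z$.} Let $e_{\mathrm{sph}}\in\mathcal H_q$ be the spherical idempotent. A simple $\mathcal H_q$-module on which $\fd\ne0$ is a full principal series, so it is spherical. Hence
\begin{equation}\label{spherical}
\fd^l\in\mathcal H_q\,e_{\mathrm{sph}}\,\mathcal H_q\quad\text{for some }l.
\end{equation}
Let $\fp$ be the ideal of $z$ in $\TT^v$, and rescale $e$ so that $z(e)=1$. By Lemmas \ref{fitting} and \ref{tangent}, there is $f$ with $z(f)\ne0$ such that $f\fp\subseteq(\fd)$ on the fiber of $M^v$ at the nebentypus of $z$. By \eqref{spherical} and Lemma \ref{family}, $f^le^kx\to0$ on this fiber for all $x\in\fp^{l+1}$.

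It follows that $f^l(1-(1-e^k)^{l+1})$ converges as $k\to\infty$, since consecutive terms differ by an integral multiple of $f^le^k(1-e)^{l+1}$. The limit is killed by $\fp^{l+1}$, and it acts invertibly on the $\fp$-power torsion $M_0$ of the fiber. So $M_0$ is a direct summand, and its projector is a limit of Hecke operators.

As in Lemma \ref{family}, this projector extends to a neighborhood of $z$ in $P$. For each quotient $C$ of $\widehat P$, we obtain a completed free $C$-module $\widehat M_C$ with fiber $M_0$. The completion $\widehat\TT$ of $\TT^v\otimes\widehat P$ at $z$ acts on it, and so does $\mathcal H_q$. We have $e_{\mathrm{sph}}\widehat M_C=\mathcal L\otimes C$. Put $w'=\fd-\theta(\fd)$. By \eqref{spherical}, $\fd^lw'$ kills $\widehat M_C$.

\emph{Step 2: if $C$ is a domain in which $b\ne0$, then $w'\widehat M_C\ne0$.} Otherwise $\fd$ acts as a unit times $b$. Then $b^l\widehat M_C\subseteq\mathcal H_q(\mathcal L\otimes C)$, so $\dim M_0\le m!$. Hence $\widehat M_{\widehat P}$ is a lattice in the principal series generated by $\mathcal L$, which is generically irreducible of dimension $m!$. The pairing of \S2.5 is perfect on this lattice. Taking adjoints preserves $\mathcal H_q$ and fixes $e_{\mathrm{sph}}$.

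Localize at $(b)$ and reduce. The reduction has two constituents, exactly one of which is spherical. By self-duality it is semisimple. The weight lines $(\alpha_1,\alpha_2,\dots)$ and $(\alpha_2,\alpha_1,\dots)$ belong to different constituents. So the two intertwining operators between these lines are both divisible by $b$. But their composite is a unit times $(\alpha_1-q\alpha_2)(\alpha_2-q\alpha_1)$, which is a unit times $b$. This is a contradiction.

\emph{Step 3: an unramified curve.} By Lemma \ref{tangent}, $\widehat\TT/(\fd)$ is a quotient of $\widehat P$. By Step 2, $w'\widehat M_{\widehat P}$ is a nonzero torsion-free module killed by $\fd^l$. So $\widehat\TT/(\fd)=\widehat P$. This deformation differs from $\theta$, so it is not split. By Lemma \ref{rigid}, its module $\mathcal B_{12}$ is free of rank one. Thus $\log\tau_v$ is given by a non-unit $\mathsf n\in\widehat P$.

Modulo $b$ this deformation agrees with $\theta$, since $\theta(\fd)\in(b)$. Modulo $b$ it therefore gives an extension of $\rho_2$ by $\rho_1\exp(a\kappa)$ that lifts $\phi$. By Proposition \ref{point}(ii), this extension must ramify at $v$. So $b\nmid\mathsf n$. Let $C$ be the quotient of $\widehat P$ by a prime factor of $\mathsf n$. The deformation over $C$ is unramified at $v$, so it defines a map $R^\circ\to C$. Let $B$ be its image, and let $\theta_B:\TT^v\to B$ be the induced map. In $B$ we have $\fd_\nu=0$ and $b\ne0$. Hence $w\ne0$, and so $\Theta=0$.

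\emph{Step 4: analytic continuation.} Let $\fp_B$ be the kernel of $\theta_B$ on $\TT^v\otimes_\Lambda B$, and rescale $e$ so that $\theta_B(e)=1$. By Lemma \ref{fitting}, there is $f$ with $z(f)\ne0$ and $f\fp_B\subseteq(\fd)$. As $w'$ kills $\mathcal L$, we have $f^lw'e^kx\to0$ on $M^v(B)[1/p]$ for all $x\in\fp_B^l$. As in Step 1, $f^lw'(1-(1-e^k)^l)$ converges to an operator killed by $\fp_B^l$. On $\widehat M_C$ this operator acts as $f^lw'$, so it is nonzero by Step 2.

Multiply it by suitable elements of $\fp_B$ and take a coordinate. We obtain a nonzero functional $M^v(B)\to B$ with eigensystem $\theta_B$. So all points of $B[1/p]$ outside a proper closed subset occur at level $v$. By Noether normalization, $B$ is finite over a power series ring over $\cO$ in at least one variable. Hence such points exist arbitrarily close to the boundary of $\Omega$.
\end{proof}

\subsection{Level lowering}

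\begin{prop}\label{lower}
If $z_\nu\in\Omega$ occurs at level $v$ for each large $\nu$, then $(w\xi_\nu)(z_\nu)\to0$.
\end{prop}
\begin{proof}
We now allow a nebentypus at $v$, as at the primes of $Q$. Write $\Phi,\tau,U_i,\delta_i$ for the corresponding elements, and define $\mathsf P$ and $\xi$ as above with $U_i$ in place of $\alpha_i$. Put
$$y=t_u\prod_{i\le2<j}\big((U_i-U_j)(U_i-qU_j)(U_j-qU_i)\big)^{m!}.$$
We claim that, possibly after interchanging the indices $1$ and $2$,
\begin{equation}\label{relation}
y\cdot\tr D\big(\gamma\,\mathsf P(\Phi)(\Phi-U_1)(\tau-\delta_2)\big)=0.
\end{equation}
It suffices to check this for each $N$, on a generalized eigenspace of classical forms on which $y\ne0$. There $\mathsf P(\Phi)$ is supported on a two-dimensional local summand with characters $(U_1,\delta_1)$ and $(U_2,\delta_2)$. If $\tau$ is scalar on this summand, the claim is clear. Otherwise the two characters differ, so $U_1$ and $U_2$ act by scalars. If $\delta_1\ne\delta_2$, the summand splits and the claim follows. In the remaining case it is a Steinberg representation. Only one ordering of its two characters occurs in the Jacquet module, so the image of $\tau-\delta_2$ is the eigenline of $U_1$ for all such forms, or that of $U_2$ for all such forms. This proves the claim.

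Fix $j$. Choose $c_2$ such that $p^{c_2}e$ is integral. Since $w$ kills $\mathcal L$, Lemma \ref{family} gives an integer $k$ such that $p^{c_2k}e^kw$ kills the spherical module modulo $p^J$, where $J=c_2k+j$. This holds at every nebentypus in $P$.

Let $\mathcal M$ be the patched module with coefficients in $(\cO'/p^J)[t]/(t^2)$. At $Q$ we give it the nebentypus of $z_\nu$, and at $v$ we take $(\delta_i)=(1+t,1-t,1,\dots,1)$. If $\nu$ is large in terms of $J$, then $\mathcal M$ is free over this ring, $S_m$ acts on $\mathcal M/t$, and the transposition $(12)$ acts on $\mathcal M$. So \eqref{relation} holds on $\mathcal M$ for both orders of the indices. Subtracting the two relations gives
\begin{equation}\label{difference}
2t\,y\,\xi=(U_1-U_2)\,y\,\upsilon,\qquad\text{where }\ \upsilon=\tr D\big(\gamma\,\mathsf P(\Phi)(2\tau-\delta_1-\delta_2)\big).
\end{equation}

Let $\varphi$ be an eigenfunctional for $z_\nu$. After enlarging $\cO'$, we may assume that it is surjective and is an eigenfunctional for the $U_i$. Reduce it modulo $p^J$, and apply an element of $S_m$ so that $U_i$ has eigenvalue $\alpha_i$. Since $z_\nu$ is unramified at $v$, we have $\varphi\circ\upsilon=0$.

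Let $x$ be the product of $p^{c_2k}e^kw$ with all the factors of the Vandermonde product except $U_1-U_2$. By \eqref{vandermonde}, $(U_1-U_2)x$ kills $\mathcal M/t$. So for $\mathsf m\in\mathcal M$ we can write $(U_1-U_2)x\mathsf m=t\mathsf m'$. By \eqref{difference} and freeness,
$$2y\xi x\,\mathsf m\equiv y\upsilon\,\mathsf m'\pmod t.$$
Applying $\varphi$ gives $(2y\xi x)(z_\nu)\equiv0\pmod{p^J}$. By the choice of $\Omega$, it follows that $|(w\xi_\nu)(z_\nu)|\le C_0|p|^j$, with $C_0$ independent of $j$ and $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{selmer}]
Take the points $z_\nu$ of Proposition \ref{raise}. By Proposition \ref{lower}, the values of $\fd_\infty$, $w\xi_\infty$ and $\Theta$ at $z_\nu$ tend to zero. By \eqref{isolated}, all the $y_i(z_\nu)$ tend to zero. This contradicts $\max_i|y_i(z_\nu)|\ge|p|^{r+1}$.
\end{proof}

\section{Proof of the Main Theorem}

We first exclude constituents that are not conjugate self-dual. For systems of type $G_2$, this is the case of $\mathrm{SL}_3$.

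\begin{prop}\label{selfdual}
Every constituent $U$ of $\rho$ satisfies $U^\dagger\simeq U$. Consequently $V\simeq\rho$.
\end{prop}
\begin{proof}
Suppose not. By Lemma \ref{split}, $V$ has an irreducible subrepresentation $U\not\simeq U^\dagger$. Then $U\subseteq U^\perp$.

The group $\Sel(\Hom(\eta_j,U))$ injects into $\Sel(\Hom(\eta_j,V))$, which vanishes by Theorem \ref{selmer}. So $\chi(\Hom(\eta_j,U))\le0$. For $|h|\le n_0$ we have $\sum_{|h'|\le n_0}\sgn(h-h')=2h$. Hence \eqref{sign} and Proposition \ref{reduction}(iii) give
$$\chi(\Hom(V/U,U))+\sum_j\chi(\Hom(\eta_j,U))=-\sum_\sigma\mathrm{HT}_\sigma(\det U).$$
The right side is zero, because $\det U$ is an algebraic Hecke character of weight zero. Therefore $\chi(\Hom(V/U,U))\ge0$.

Let $N_1\subseteq\ad V$ be the nilpotent radical of the stabilizer of the flag $U\subseteq U^\perp$. Let $N_2=\Hom(V/U^\perp,U)\subseteq N_1$. Both are stable under $\Gal_F$, and $N_1/N_2$ is induced from $\Hom(U^\perp/U,U)$. As the polarization is symmetric, each complex conjugation has trace $-\dim U$ on $N_2$. Thus $2\chi(N_2)=\chi(N_2|_{\Gal_K})+d\dim U$, and
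$$\chi(N_1)+\chi(N_2)=\chi(\Hom(V/U,U))+d\dim U\ge d>2n^2.$$
On the other hand, $\Sel(\ad V)=0$. So $\chi(N_i)\le\dim\Sel(N_i)\le\dim H^0(F,\ad V/N_i)\le n^2$ for $i=1,2$. This is a contradiction. The last assertion follows from Lemma \ref{split}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\rho=\rho_1\oplus\rho'$ with both summands nonzero. Take $\Pi=\pi$ in Section 2. By Theorem \ref{selmer}, Proposition \ref{selfdual} and Lemma \ref{rigid}, the ring $R$ has no nonzero tangent vector at $\rho$ with constant nebentypus.

Fix $v\in Q$. Let $\omega_N:\Gal_K\to\Delta_{v,N}$ be the characters used to construct $\kappa_v$, and put $B_N=\cO[\Delta_{v,N}]$. The representation $\rho_1\omega_N\oplus\rho'$ over $B_N$ is conjugate self-dual, and its nebentypus makes $B_N$ a $\Lambda$-algebra. Let $X_N$ be the $B_N$-subalgebra of $\End(M_N\otimes B_N)\times B_N$ generated by the values of the determinant and by the $U_{v',i}$ for $v'\in Q$. We use the Hecke action on the first factor and $\rho_1\omega_N\oplus\rho'$ on the second. Let $\fp_N$ be the kernel of $X_N\to B_N$. Lemma \ref{fitting} gives elements $f_N$ with $f_N\fp_N=0$ whose values at $\rho$ have a nonzero limit.

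Thus $f_N(M_N\otimes B_N)[1/p]$ is spanned by automorphic forms with Galois representations $\rho_1\omega\oplus\rho'$, where $\omega$ is a specialization of $\omega_N$. We claim that any such $\omega$ is unramified at $v_N$. Let $\{r_\lambda\}_\lambda$ be the compatible system of the form. It agrees with $\{\rho_\lambda\}_\lambda$ on $\ker\omega$. Since $\rho_{\lambda_0}$ is Lie-irreducible, $r_{\lambda_0}\simeq\rho_{\lambda_0}\otimes\omega'$ for a character $\omega'$ of finite order. Hence $\rho_1\omega\oplus\rho'\simeq\rho\otimes\omega'$. Inertia at $v_N$ acts by scalars on the right side, which proves the claim.

So $([\omega_N(\tau_v)]-1)f_N$ kills $M_N\otimes B_N$ for every $N$. Pass to the limit and restrict to the line of twists in the disc. There $[\omega_N(\tau_v)]-1$ becomes a nonzero function. The operator $(f_N)$ acts on the free module $\mathcal L$ of Lemma \ref{family} by a function that is nonzero at the origin. So their product cannot kill $\mathcal L$. This contradiction shows that $\rho$ is irreducible.
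\end{proof}

\section{Applications}

\begin{proof}[Proof of Corollary \ref{g2}]
By \cite[Lemma 3.2]{Dai26}, after a twist all the monodromy groups are connected and semisimple. By \cite[Lemma 3.1]{Dai26}, each of them is $G_2$, $\mathrm{SL}_3$ or $\mathrm{SO}_4$, and the last two act reducibly. Theorem \ref{main} excludes these two.
\end{proof}

\begin{proof}[Proof of Corollary \ref{adjoint}]
By Theorem \ref{main}, $\rho_\lambda$ is irreducible. If it became reducible over $K(\zeta_{p^\infty})$, Clifford theory would give a nontrivial self-twist by a finite order character of $\Gal(K(\zeta_{p^\infty})/K)$. By strong multiplicity one, $\pi$ would have the same self-twist. So $\rho_\lambda$ stays irreducible over $K(\zeta_{p^\infty})$, and \cite{Th22} applies.
\end{proof}

\end{document}
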